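# Unconditional stability and convergence of the unweighted space–time Galerkin method for retarded potential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The space–time Galerkin boundary element method of Bamberger and Ha-Duong is analysed with a weight $e^{-2\sigma t}$, $\sigma>0$, but is implemented with $\sigma=0$. We prove that the unweighted marching-on-in-time method is stable and convergent on every piecewise $C^1$ obstacle or screen in dimension $d\ge2$. The result holds for every polynomial degree in time, for variable time steps, and for arbitrary conforming spaces on the boundary. There is no CFL condition, and the stability constant does not depend on the final time. One proof covers the acoustic single-layer and hypersingular equations, the electric field integral equation, and isotropic elastodynamics. For smooth boundaries and densities, degree $p$ in time gives order $p+1$ in the energy norm. The main tool is an uncertainty principle for distributions carried by hypersurfaces.

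## 1. Introduction

Sayas [14] proved that Galerkin discretization in space of the indirect first-kind retarded potential equations conserves energy, provided the energy is measured on both sides of the boundary $\Gamma$. A computation must also discretize time. For the single-layer equation $V\phi=g$, the Galerkin method used in practice is

$$\int_0^T\langle \partial_tV\phi_h,\psi\rangle_\Gamma\,dt=\int_0^T\langle \partial_t g,\psi\rangle_\Gamma\,dt ,\tag{1}$$

where $\phi_h$ and $\psi$ are discontinuous piecewise polynomials in time. The linear system is block triangular and is solved by marching on in time. Whether (1) is stable and convergent is a long-standing question.

**Previous results.**

- Bamberger and Ha-Duong [4] proved weak coercivity and convergence after replacing $dt$ by $e^{-2\sigma t}dt$ with $\sigma>0$. This changes the scheme, and the constants degenerate as $\sigma\to0$. Later a priori analyses keep the weight [2, 5, 7], while computations drop it [3, 18, 19]. For example, the 2026 paper [15] states stability for $\sigma>0$ and then computes with $\sigma=0$.
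- For $\sigma=0$, coercivity is known in one space dimension [3, 17], and in weaker forms on flat screens [3, 6]. A continuous inf-sup theory is given in [16]. The recent discrete stability analysis [9] is one-dimensional.
- Testing with the discrete solution gives an energy identity at the grid times. This is well known and underlies the conservative coupling schemes of [1]; see the review [11]. It does not control the field between grid times.
- Convolution quadrature [13] has a stability and convergence theory, but it is a different method.

**What is new.** Theorem 1 gives a uniform discrete inf-sup inequality, a stability bound and a best-approximation estimate for (1) and its hypersingular, electromagnetic and elastic analogues. Theorem 2 gives convergence rates. Theorem 3 is the fully discrete counterpart of Sayas's theorem and adds convergence for all finite-energy data. To my knowledge, no convergence theorem for the unweighted method on general curves or surfaces was known, even at lowest order.

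**Idea of the proof.** As in [14], we work with the wave generated in all of $\mathbb R^d$. On a step of length $\tau$, a polynomial source can excite a wave of frequency $\lambda$ that vanishes at the end of the step and is invisible to every test function. For piecewise constants this happens when $\tau\lambda\in\{2\pi,4\pi,\dots\}$, much like the step-size resonances of trigonometric integrators [8, Ch. XIII]. Section 5 shows that, for every degree, such resonances are the only obstruction. Section 4 shows that a source carried by a hypersurface cannot concentrate on them.

## 2. Setting and results

### Waves and sources

Let $d\ge2$ and $D=\sum_{i=1}^dA_i\partial_i$, where the $A_i$ are real constant $m'\times m$ matrices. Put $A(\xi)=\sum_i\xi_iA_i$. We make two assumptions.

**(W)** There are distinct speeds $c_1,\dots,c_J>0$ such that every nonzero eigenvalue of $A(\xi)^TA(\xi)$ is one of the numbers $c_j^2|\xi|^2$.

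**(G)** $\Gamma\subset\mathbb R^d$ is a union of $M<\infty$ compact sets, each contained in an embedded $C^1$ hypersurface.

Assumption (G) allows curvilinear polygons and polyhedra, screens, junctions of screens, and trapping obstacles.

Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2(\mathbb R^d)$ norm and inner product. Set

$$H=L^2(\mathbb R^d)^m,\qquad \mathcal V=\{v\in H:Dv\in L^2\},\qquad L=D^*D:\mathcal V\to\mathcal V',\qquad \Lambda=L^{1/2}.$$

Let $\mathcal V_0$ be the closure of $C_c^\infty(\mathbb R^d\setminus\Gamma)^m$ in $\mathcal V$. Its annihilator is the space of densities

$$X=\{f\in\mathcal V':\operatorname{supp}f\subset\Gamma\}.$$

For $0<\tau\le1$ we use the mutually dual norms

$$\|v\|_\tau^2=\tau^{-2}\|v\|^2+\|Dv\|^2,\qquad \|f\|_{*,\tau}=\|(\tau^{-2}+L)^{-1/2}f\|\le\|f\|_*:=\|f\|_{*,1}.$$

For $v\in\mathcal E:=C([0,T];\mathcal V)\cap C^1([0,T];H)$ put

$$|v(t)|_E^2=\|\dot v(t)\|^2+\|Dv(t)\|^2,\qquad \|v\|_{E,I}=\sup_{t\in I}|v(t)|_E .$$

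If $I=(a,a')$ and $\psi\in W^{1,1}(I;\mathcal V')$, we interpret $\int_I\langle\psi,\dot v\rangle\,dt$ as

$$b_I(v,\psi)=\langle\psi(a'),v(a')\rangle-\langle\psi(a),v(a)\rangle-\int_I\langle\dot\psi,v\rangle\,dt .$$

If $\psi$ is only piecewise $W^{1,1}$, we sum over its finitely many pieces. The subscript $I$ is omitted when $I=(0,T)$.

A source is *admissible* if it has the form $g=F+D^*K$, with $F\in L^1(0,T;H)$ and $K$ piecewise $W^{1,1}$ with values in $L^2$. Define

$$\|g\|_{\rm src}=\inf_{g=F+D^*K}\Big(\int_0^T\|F\|\,dt+\operatorname{Var}K\Big),$$

where $\operatorname{Var}K$ is the total variation in time of $K$ extended by zero to $\mathbb R$. Every piecewise $W^{1,1}$ function $g$ with values in $\mathcal V'$ is admissible: take $F=(1+L)^{-1}g$ and $K=DF$.

The *retarded potential* $Ug\in\mathcal E$ is the solution of $\ddot v+Lv=g$ with zero initial data. By Lemma 4 below, $\|Ug\|_E\le2\|g\|_{\rm src}$.

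### The method

Choose a grid $0=t_0<t_1<\dots<t_{n_T}=T$, with steps $I_n=(t_{n-1},t_n)$ of length $\tau_n\le1$. The bound $1$ only fixes the unit of time. Choose degrees $0\le p_n\le p$ and arbitrary finite-dimensional spaces $Y_n\subset X$. Let

$$\mathbb S=\{\psi:\psi|_{I_n}\in\mathbb P_{p_n}(I_n;Y_n)\text{ for all }n\},$$

$$\|\psi\|_{I}=\sup_{t\in I}\|\psi(t)\|_{*,|I|},\qquad \|\psi\|_{\mathbb S}=\max_n\|\psi\|_{I_n}.$$

The boundary datum is the trace of a given $G\in\mathcal E$. An *exact density* is an admissible $X$-valued function $f$ with $Uf(t)-G(t)\in\mathcal V_0$ for all $t$. The Galerkin method is:

$$\text{find }f_h\in\mathbb S\text{ such that}\quad b(Uf_h,\psi)=b(G,\psi)\quad\text{for all }\psi\in\mathbb S.\tag{2}$$

Suppose $\Gamma=\partial\Omega$ is Lipschitz, with outward normal $\nu$ and surface measure $\delta_\Gamma$. Then (2) contains the following standard schemes. On screens one uses densities supported in the screen.

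**(a) Sound-soft scattering.** Take $D=\nabla$. Then $X=\{\phi\delta_\Gamma:\phi\in H^{-1/2}(\Gamma)\}$, $U$ is the single-layer potential, and (2) is (1).

**(b) Sound-hard scattering.** Take $D=\operatorname{div}$. Then $X=\{\varphi\nu\delta_\Gamma:\varphi\in H^{1/2}(\Gamma)\}$. Let $u$ be the double-layer potential with jump $\varphi$ (exterior minus interior), where $\varphi(0)=0$. The field $w=U(\dot\varphi\nu\delta_\Gamma)$ satisfies $\dot w=-\nabla u$ off $\Gamma$ and $\operatorname{div}w=-\dot u$. Thus $|w|_E$ is the acoustic energy norm. The form in (2) is $\int_0^T\langle W\varphi,\dot\chi\rangle_\Gamma\,dt$, where $W\varphi=-\partial_\nu u$ and $\varphi,\chi$ are continuous of degree $p_n+1$ in time. The case $p=0$ is the scheme of [15].

**(c) Perfect conductors.** Take $d=3$ and $D=\operatorname{curl}$. Then $X$ consists of the currents $j\delta_\Gamma$ with $j\in H^{-1/2}(\operatorname{div}_\Gamma)$. For $w=U(j\delta_\Gamma)$, the electric and magnetic fields are $-\dot w$ and $\operatorname{curl}w$. So (2) is the Galerkin method for the electric field integral equation.

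**(d) Elastodynamics.** Let $\mathsf C$ be a positive isotropic elasticity tensor and $\varepsilon$ the symmetric gradient. The choice $D=\mathsf C^{1/2}\varepsilon$ gives the single-layer equation. Its formal adjoint gives the hypersingular equation, as in (b).

### Results

From now on, $C$ depends only on $\Gamma$, $D$ and $p$. In particular, it is independent of $T$, the time grid and the spaces $Y_n$.

**Theorem 1 (stability).** *Let $v\in\mathcal E$ satisfy $\ddot v+Lv=\theta+g$, with $\theta\in\mathbb S$ and $g$ admissible. Then*

$$\|v\|_E+\|\theta\|_{\mathbb S}\le C\Big(|v(0)|_E+\|g\|_{\rm src}+\sup_{0\ne\psi\in\mathbb S}\frac{b(v,\psi)}{\|\psi\|_{\mathbb S}}\Big).\tag{3}$$

*Consequently:*

1. *The form $b(U\theta,\psi)$ satisfies a uniform inf-sup condition on $(\mathbb S,\|\cdot\|_{\mathbb S})$, and (2) has a unique solution.*
2. *If $\dot G\in\mathcal E$, then $\|Uf_h\|_E+\|f_h\|_{\mathbb S}\le C\big(|G(0)|_E+\int_0^T|\dot G|_E\,dt\big)$.*
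3. *If $f$ is an exact density, then*
$$\|U(f-f_h)\|_E\le C\inf_{\psi\in\mathbb S}\|f-\psi\|_{\rm src}.\tag{4}$$

So the Galerkin field obeys, up to a constant, the bound that the energy inequality gives for the best approximation of the density. The field error also controls the density in a mesh-independent norm. Integrating the wave equation in time gives

$$\Big\|\int_0^t(f-f_h)\,ds\Big\|_*\le(1+t)\,\|U(f-f_h)\|_E .$$

In case (b), the left side is equivalent to $\|\varphi(t)-\varphi_h(t)\|_{H^{1/2}(\Gamma)}$.

For the next two theorems let $p_n=p$, $Y_n=Y$ and $\tau=\max_n\tau_n$. Let $P$ be the orthogonal projection of $\mathcal V'$ onto $Y$. The spatial approximation error is

$$e_Y(f)=\|(f-Pf)(0)\|_*+\int_0^T\big(\|f-Pf\|_*+\|\dot f-P\dot f\|_*\big)\,dt .$$

**Theorem 2 (rates).** *Let $f\in W^{p+1,1}(0,T;X)$ be an exact density.*

1. *We have*
$$\|U(f-f_h)\|_E\le C\Big(e_Y(f)+\sum_n\tau_n^p\int_{I_n}\|f^{(p+1)}\|_{*,\tau_n}\,dt\Big).$$
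*The sum is always $o(\tau^p)$. It is $O(\tau^{p+1/2})$ in case (b), and also in case (a) if $\phi^{(p+1)}\in L^1(0,T;L^2(\Gamma))$.*

2. *Suppose in addition that $\Gamma=\partial\Omega$ is smooth and $f=\phi\delta_\Gamma$, where $\phi\in H^{p+1}(0,T;H^1(\Gamma)^m)$ takes values in the range of $A(\nu)^T$. Then*
$$\|U(f-f_h)\|_E\le C\Big(e_Y(f)+(1+T)\,\tau^{p+1}\|\phi^{(p+1)}\|_{L^2(0,T;H^1(\Gamma))}\Big).$$

The range condition is void in (a). It says that $\phi$ is normal in (b) and tangential in (c). For example, in case (a) with a smooth boundary and density, boundary elements of degree $k$ and size $h$ give the error $O(h^{k+3/2}+\tau^{p+1})$, with no relation between $h$ and $\tau$.

Let $L_0$ be the self-adjoint operator in $H$ defined by the form $(Dv,Dw)$ on $\mathcal V_0$. Given initial data in $\mathcal V_0\times H$, let $v$ solve the scattering problem $\ddot v+L_0v=0$. Let $v^{\rm free}$ be the free wave with the same data. The discrete total field is $v_h=v^{\rm free}+Uf_h$, where $f_h$ solves (2) with $G=-v^{\rm free}$.

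**Theorem 3 (finite-energy scattering).** *We have $|v_h(t_n)|_E=|v(0)|_E$ for all $n$, and $\|v_h\|_E\le C|v(0)|_E$. If $T$ is fixed, $\tau\to0$, and $P\to\mathrm{Id}$ strongly on $X$, then $\|v-v_h\|_E\to0$.*

## 3. Energy estimates

The first lemma is standard. We include it to fix the meaning of the identities for rough sources.

**Lemma 4.** *Let $\theta$ be piecewise $W^{1,1}$ with values in $\mathcal V'$, and let $g$ be admissible. For initial data in $\mathcal V\times H$, the equation $\ddot v+Lv=\theta+g$ has a unique solution $v\in\mathcal E$. On each interval $I=(a,a')$,*

$$\Big|\tfrac12|v(a')|_E^2-\tfrac12|v(a)|_E^2-b_I(v,\theta)\Big|\le\|g\|_{\rm src}\|v\|_{E,I}.\tag{5}$$

*In particular, if $\theta=0$, then $\|v\|_{E,I}\le|v(a)|_E+2\|g\|_{\rm src}$.*

*Proof.* Write $g=F+D^*K$, $\eta=\theta+D^*K$ and $y=(1+L)^{-1}\eta$. On each piece, the pair $(v-y,\dot v)$ solves the first-order wave system with source $(-\dot y,F+y)\in L^1(\mathcal V\times H)$. Duhamel's formula gives existence, uniqueness and continuity. We continue from piece to piece with the Cauchy data of $v$.

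The identity

$$\tfrac12|v(a')|_E^2-\tfrac12|v(a)|_E^2=\int_I(F,\dot v)\,dt+b_I(v,\eta)$$

is elementary after applying the projection $\mathbf 1_{[0,k]}(\Lambda)$, and it passes to the limit $k\to\infty$. Since $Dv$ is continuous in time, $|b_I(v,D^*K)|\le\operatorname{Var}K\,\sup_I\|Dv\|$. This proves (5). The last assertion follows by applying (5) on subintervals. ∎

**Lemma 5.** *Let $|I|=\tau\le1$ and $\psi\in\mathbb P_p(I;\mathcal V')$. For every interval $I'\subset I$ and every $z\in\mathcal E$,*

$$|b_{I'}(z,\psi)|\le C\|z\|_{E,I}\|\psi\|_I.\tag{6}$$

*If $\ddot w+Lw=\psi$ on $I$, with zero data at the left endpoint, then*

$$\|w\|_{E,I}+\sup_I\|w\|_\tau\le C\|\psi\|_I.\tag{7}$$

*Proof.* Let $a$ be the left endpoint of $I$. Replacing $z$ by $z-z(a)$ does not change $b_{I'}(z,\psi)$, and $\|z(t)-z(a)\|_\tau\le\sqrt5\,\|z\|_{E,I}$. Markov's inequality for polynomials gives $\int_I\|\dot\psi\|_{*,\tau}\,dt\le C\|\psi\|_I$. This proves (6). By (5) and (6), $\|w\|_{E,I}^2\le C\|w\|_{E,I}\|\psi\|_I$, and (7) follows. ∎

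## 4. An uncertainty principle

For a Borel set $R\subset(0,\infty)$ define the dilation-invariant density

$$\operatorname{dens}R=\sup_{a>0}\frac{|R\cap(0,a)|}{a}.$$

We use the unitary Fourier transform and write $\Gamma_r=\{x:\operatorname{dist}(x,\Gamma)\le r\}$.

**Proposition 6.** *For every $\delta>0$ there is $\epsilon>0$ with the following property. If $\operatorname{dens}R\le\epsilon$, $0<\tau\le1$, and $f\in H^{-1}(\mathbb R^d)$ is supported in $\Gamma$, then*

$$\int_{|\xi|\in R}\frac{|\hat f(\xi)|^2}{\tau^{-2}+|\xi|^2}\,d\xi\le\delta\int_{\mathbb R^d}\frac{|\hat f(\xi)|^2}{\tau^{-2}+|\xi|^2}\,d\xi .$$

This is in the spirit of the uncertainty principles for thin sets discussed in [12]. The proof uses a restriction estimate of Agmon–Hörmander type (compare [10, §7.1]), which we derive by the usual $TT^*$ argument. We first treat a single scale.

**Lemma 7.** *For every $\delta>0$ and $N\ge1$ there is $\epsilon>0$ with the following property. Let $\operatorname{dens}R\le\epsilon$ and $0<r\le1$. Let $Q$ be the Fourier projection onto $\{\xi:|\xi|\in R,\ |\xi|\le N/r\}$. Then $\|Qg\|\le\delta\|g\|$ for every $g\in L^2$ supported in $\Gamma_r$.*

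*Proof.* Let $\beta\in(0,1)$, to be chosen, and put $\kappa=\beta/(4N)$.

**Step 1: localization.** By (G) and compactness, there is $\rho>0$ such that the part of $\Gamma$ in any ball of radius $\rho$ is covered by $M$ graphs of $\kappa$-Lipschitz functions $\mathbb R^{d-1}\to\mathbb R$. Each graph is taken in its own orthonormal coordinates.

Tile $\mathbb R^d$ by cubes of diameter $\rho/2$, and suppose for now that $r\le\rho/2$. By restricting $g$ to disjoint measurable sets, we can write $g=\sum_{i=1}^{n_0}g_i$ so that:

- $\sum_i\|g_i\|^2=\|g\|^2$, and $n_0$ is independent of $r$ and $g$;
- each $g_i$ is supported in one cube, with at most $M$ indices per cube;
- each $g_i$ is supported in $\{|x_d-\varphi_i(x')|\le2r\}$, where $\varphi_i$ is $\kappa$-Lipschitz and the last coordinate axis has direction $\nu_i$.

Fix $\chi_0\in C_c^\infty(\mathbb R)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. Let $B_i$ be the Fourier multiplier $\chi_0(r\,\xi\cdot\nu_i/\beta)$. Then

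$$\|Qg\|\le\Big\|\sum_iB_ig_i\Big\|+\sum_i\|Q(1-B_i)g_i\|.\tag{8}$$

**Step 2: small normal frequencies.** The operator $B_i$ is convolution in the direction $\nu_i$ with $(\beta/r)k(\beta s/r)$, where $k$ is a fixed Schwartz function. Split this kernel at $|s|=\rho$, and write $B_i=B_i'+B_i''$ for the inner and outer parts.

On each line parallel to $\nu_i$, the function $g_i$ is supported in an interval of length $4r$. Young's inequality on these lines gives

$$\|B_i'g_i\|\le(\beta/r)^{1/2}\|k\|_{L^2}\,(4r)^{1/2}\|g_i\|\le C\beta^{1/2}\|g_i\|.$$

Each $B_i'g_i$ is supported within distance $\rho$ of its cube. The overlap of these supports is therefore bounded in terms of $d$ and $M$ only. We estimate $B_i''$ by the $L^1$ norm of its kernel and obtain

$$\Big\|\sum_iB_ig_i\Big\|\le\Big(C\beta^{1/2}+n_0^{1/2}\int_{|s|>\beta\rho/r}|k(s)|\,ds\Big)\|g\|.\tag{9}$$

Here $C$ is independent of $\beta$.

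**Step 3: transversal frequencies.** Fix $i$ and use its coordinates. Wherever the symbol of $Q(1-B_i)$ is nonzero, we have $|\xi_d|\ge\beta/r\ge4\kappa|\xi|$.

Choose a smooth function $0\le\alpha\le1$ on the unit sphere, equal to $1$ for $|\omega_d|\ge4\kappa$ and to $0$ for $|\omega_d|\le2\kappa$. Put

$$\mathcal K(x)=\int_{|\omega|=1}\alpha(\omega)e^{ix\cdot\omega}\,d\omega .$$

If $|x_d|\le\kappa|x|$, the critical points $\pm x/|x|$ of the phase lie at distance at least $\kappa$ from $\operatorname{supp}\alpha$. Repeated integration by parts gives

$$|\mathcal K(x)|\le C_\kappa(1+|x|)^{-d}\qquad\text{when }|x_d|\le\kappa|x|.$$

The difference of any two points $Z(x')=(x',\varphi_i(x'))$ of the graph lies in this cone. Hence, for compactly supported $u\in L^2(\mathbb R^{d-1})$ and every $\lambda>0$,

$$\begin{aligned}
\lambda^{d-1}\int\alpha(\omega)\Big|\int u(x')e^{-i\lambda\omega\cdot Z(x')}dx'\Big|^2d\omega
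&\le C_\kappa\iint\frac{\lambda^{d-1}|u(x')|\,|u(y')|}{(1+\lambda|x'-y'|)^d}\,dx'dy'\\
&\le C_\kappa\|u\|_{L^2(\mathbb R^{d-1})}^2 .
\end{aligned}$$

Apply this to the slices $u(x')=g_i(x',\varphi_i(x')+s)$ for $|s|\le2r$. The Cauchy–Schwarz inequality in $s$ gives

$$\lambda^{d-1}\int\alpha(\omega)|\hat g_i(\lambda\omega)|^2\,d\omega\le C_\kappa\,r\,\|g_i\|^2 .$$

Now integrate over $\lambda\in R\cap(0,N/r)$, a set of measure at most $\epsilon N/r$, and sum over $i$:

$$\sum_i\|Q(1-B_i)g_i\|\le(C_\kappa n_0N\epsilon)^{1/2}\|g\|.\tag{10}$$

**Step 4: choice of parameters.** Choose first $\beta$ and then $r_0\le\min(1,\rho/2)$ so that the factor in (9) is at most $\delta/2$ for $r\le r_0$. Then choose $\epsilon$ so that the factor in (10) is at most $\delta/2$. By (8), the lemma holds for $r\le r_0$.

For $r_0<r\le1$ we have $\|\hat g\|_\infty\le C\|g\|$, because $\Gamma_1$ is bounded. The frequency set of $Q$ has measure at most $C\epsilon(N/r_0)^d$. Decreasing $\epsilon$ covers this case as well. ∎

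*Proof of Proposition 6.* Take a smooth radial mollifier supported in the unit ball, and let $g_r$ be the mollification of $f$ at scale $r$. Then $g_r\in L^2$ is supported in $\Gamma_r$. Moreover $\hat g_r=\chi(r|\xi|)\hat f$, where $\chi$ is real and rapidly decreasing and $\chi(0)=1$. The weight

$$w_\tau(\xi)=\int_0^\tau\chi(r|\xi|)^2\,r\,dr=|\xi|^{-2}\int_0^{\tau|\xi|}\chi(s)^2s\,ds$$

is comparable to $(\tau^{-2}+|\xi|^2)^{-1}$, uniformly in $\tau$ and $\xi$.

For $N\ge1$, the part of this integral with $r|\xi|>N$ is at most $\gamma_Nw_\tau(\xi)$, where

$$\gamma_N=\int_N^\infty\chi^2s\,ds\Big/\int_0^1\chi^2s\,ds\longrightarrow0\qquad(N\to\infty).$$

On the remaining part, apply Lemma 7 to each $g_r$, with tolerance $\delta_1$. Since $\int_0^\tau\|g_r\|^2r\,dr=\int w_\tau|\hat f|^2$, we get

$$\int_{|\xi|\in R}w_\tau|\hat f|^2\le(\delta_1^2+\gamma_N)\int w_\tau|\hat f|^2 .$$

Choose $N$ large and $\delta_1$ small. ∎

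**Corollary 8.** *There is $\epsilon_0>0$, depending only on $\Gamma$ and $D$, such that*

$$\|\mathbf 1_R(\tau\Lambda)f\|_{*,\tau}^2\le\tfrac12\|f\|_{*,\tau}^2$$

*whenever $f\in X$, $0<\tau\le1$, $R\subset(0,\infty)$ and $\operatorname{dens}R\le\epsilon_0$.*

*Proof.* The set $R'=\bigcup_j(c_j\tau)^{-1}R$ has density at most $J\epsilon_0$. Diagonalize the symbol $A(\xi)^TA(\xi)$ of $L$. By (W), and because $0\notin R$,

$$\|\mathbf 1_R(\tau\Lambda)f\|_{*,\tau}^2\le C\int_{|\xi|\in R'}\frac{|\hat f|^2}{\tau^{-2}+|\xi|^2},\qquad \int\frac{|\hat f|^2}{\tau^{-2}+|\xi|^2}\le C\|f\|_{*,\tau}^2 .$$

Apply Proposition 6 to each Cartesian component of $f$. ∎

## 5. A uniform inf-sup inequality on one time step

**Proposition 9.** *Let $I=(a,a+\tau)$ with $0<\tau\le1$, and let $Y$ be any finite-dimensional subspace of $X$. Let $\theta\in\mathbb P_p(I;Y)$, and let $w$ solve $\ddot w+Lw=\theta$ with $w(a)=\dot w(a)=0$. Then*

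$$\|\theta\|_I\le C\sup_{0\ne\psi\in\mathbb P_p(I;Y)}\frac{b_I(w,\psi)}{\|\psi\|_I}.$$

*Proof.* Put $t=a+\tau s$. Replace $D,L,w,\theta,\psi$ by $\tau D,\tau^2L,w/\tau,\tau\theta,\tau\psi$, keeping the same letters. The equation becomes $w''+Lw=\theta$ on $(0,1)$, and the value of $b_I(w,\psi)$ is unchanged. We keep $\Lambda$ for the original operator, so that now $L=(\tau\Lambda)^2$.

Let $\|v\|_+^2=\|v\|^2+\|Dv\|^2$, with dual norm $\|\cdot\|_-$. The norm $\|\theta\|_I$ becomes $\max_s\|\theta(s)\|_-$, and (7) gives

$$\max_s\big(\|w(s)\|_++\|w'(s)\|\big)\le C\max_s\|\theta(s)\|_- .\tag{11}$$

Suppose the proposition is false. Then there is a sequence of triples $(\tau,Y,\theta)$ with $\max_s\|\theta(s)\|_-=1$ along which the supremum tends to zero. All limits below refer to this sequence and to the norms belonging to each of its terms.

For a fixed real polynomial $q$ write

$$w_q=\int_0^1qw\,ds,\qquad \theta_q=\int_0^1q\theta\,ds\in Y .$$

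The norms $\|w_q\|_+$ and $\|\theta_q\|_-$ stay bounded. Integrating the equation against $q$ gives

$$\theta_q=Lw_q+w_{q''}+q(1)w'(1)-q'(1)w(1).\tag{12}$$

**Step 1: the final state tends to zero.** Test with $\psi=\theta$. By (5),

$$\|w'(1)\|^2+\|Dw(1)\|^2=2b_I(w,\theta)\to0 .$$

Next test with the constant $\psi=\theta_q$, and with $\psi(s)=\theta_q\int_s^1r$, where $r$ is a polynomial of degree at most $p-1$. For every fixed polynomial $q$, of any degree, we obtain

$$\langle\theta_q,w(1)\rangle\to0,\qquad \langle\theta_q,w_r\rangle\to0\quad(\deg r\le p-1).\tag{13}$$

Take $q(s)=s$ in (12) and pair with $w(1)$:

$$\|w(1)\|^2=(Dw_q,Dw(1))+(w'(1),w(1))-\langle\theta_q,w(1)\rangle\to0 .$$

Thus $\|w(1)\|_++\|w'(1)\|\to0$, and (12) reduces to

$$\|\theta_q-Lw_q-w_{q''}\|_-\to0 .\tag{14}$$

**Step 2: the lower moments tend to zero.** We claim that $\|w_r\|_+\to0$ whenever $\deg r\le p-1$. There is nothing to prove if $p=0$. Otherwise we use induction on $\deg r$, so we may assume that $\|w_{r''}\|\to0$.

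Take $q=r$ in (14) and pair with $w_r$. By (13),

$$\|Dw_r\|^2=-(w_{r''},w_r)+o(1)\to0 .$$

Now take any $q$ with $q''=r$ and again pair with $w_r$:

$$\|w_r\|^2=-(Dw_q,Dw_r)+o(1)\to0 .$$

This proves the claim.

**Step 3: reduction to one Legendre mode.** By (14) and Step 2, $\|\theta_q\|_-\to0$ for $\deg q\le p-1$. Let $\ell$ be the Legendre polynomial of degree $p$ on $[0,1]$, normalized by $\ell(1)=\max|\ell|=1$. The Legendre expansion of $\theta$ yields $f\in Y$ with

$$\max_s\|\theta(s)-\ell(s)f\|_-\to0,\qquad \|f\|_-\to1 .$$

Let $y(s,\lambda)$ solve $y''+\lambda^2y=\ell$ with $y(0)=y'(0)=0$. The wave generated by $\ell f$ is $y(s,\tau\Lambda)f$. By (11), it inherits the limits for the final state and the lower moments proved in Steps 1 and 2.

Let $\mu$ be the spectral measure of $\tau\Lambda$ associated with the vector $(1+\tau^2\Lambda^2)^{-1/2}f\in H$. Its total mass is $\|f\|_-^2$. The inherited limits imply

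$$\int_{[0,\infty)}\Phi\,d\mu\to0,\tag{15}$$

where

$$\Phi(\lambda)=(1+\lambda^2)\Big[y'(1,\lambda)^2+(1+\lambda^2)\,y(1,\lambda)^2+\sum_{k=0}^{p-1}\Big(\int_0^1(1-s)^ky(s,\lambda)\,ds\Big)^2\Big].$$

The function $\Phi$ is continuous and depends only on $p$.

**Step 4: $\Phi$ is small only on a set of small density.** At $\lambda=0$ we have $y''=\ell$. The quantities squared in the bracket are then nonzero constants times the moments $\int_0^1(1-s)^j\ell\,ds$, for $0\le j\le p+1$. These moments cannot all vanish. Hence $\Phi>0$ on some interval $[0,\lambda_0]$ with $\lambda_0>0$.

Put $\tilde\ell(\lambda)=\int_0^1e^{i\lambda s}\ell(s)\,ds$. Duhamel's formula gives $y'(1,\lambda)^2+\lambda^2y(1,\lambda)^2=|\tilde\ell(\lambda)|^2$. Therefore

$$\Phi(\lambda)\ge(1+\lambda^2)|\tilde\ell(\lambda)|^2 .$$

Since $\tilde\ell$ is entire and not identically zero, $\Phi$ has finitely many zeros in each bounded interval. Integration by parts also gives

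$$i\lambda\tilde\ell(\lambda)=e^{i\lambda}-(-1)^p+O(1/\lambda).$$

Let $\epsilon_0$ be as in Corollary 8. Choose $\gamma>0$ so that the periodic set

$$Z=\{\lambda:|e^{i\lambda}-(-1)^p|<2\gamma\}$$

satisfies $|Z\cap(0,x)|\le\epsilon_0x/2$ for all $x\ge1$. Choose $\lambda_1\ge1$ beyond which the $O(1/\lambda)$ term has modulus at most $\gamma$. For sufficiently small $\eta\in(0,\gamma]$, the set $R=\{\lambda\ge0:\Phi(\lambda)<\eta^2\}$ satisfies

$$R\cap[0,\lambda_0]=\emptyset,\qquad |R\cap[0,\lambda_1]|\le\epsilon_0\lambda_0/2,\qquad R\cap[\lambda_1,\infty)\subset Z .$$

It follows that $R\subset(0,\infty)$ and $\operatorname{dens}R\le\epsilon_0$. Both $\eta$ and $R$ are independent of the sequence.

**Step 5: conclusion.** Since $f\in X$, Corollary 8 gives $\mu(R)\le\frac12\|f\|_-^2$. Hence

$$\int\Phi\,d\mu\ge\tfrac12\eta^2\|f\|_-^2\to\tfrac12\eta^2>0 ,$$

which contradicts (15). ∎

## 6. Proof of Theorem 1

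Let $\varrho_n$ be the norm of the functional $b_{I_n}(v,\cdot)$ on $\mathbb P_{p_n}(I_n;Y_n)$, equipped with $\|\cdot\|_{I_n}$. Test functions can be chosen independently on each step, so the supremum in (3) equals $\sum_n\varrho_n$. Put

$$\mathcal N=\max_{0\le n\le n_T}|v(t_n)|_E,\qquad \mathcal R=\|g\|_{\rm src}+\sum_n\varrho_n .$$

On $I_n$ write $v=w+z$, where $w$ has source $\theta$ and zero data at $t_{n-1}$. Then $z$ has source $g$, and Lemma 4 gives $\|z\|_{E,I_n}\le\mathcal N+2\mathcal R$. By (6), every test function $\psi$ on $I_n$ satisfies

$$b_{I_n}(w,\psi)=b_{I_n}(v,\psi)-b_{I_n}(z,\psi)\le C(\mathcal N+\mathcal R)\|\psi\|_{I_n}.$$

Proposition 9, with degree $p_n\le p$, bounds $\|\theta\|_{I_n}$ by $C(\mathcal N+\mathcal R)$. Then (7) gives the same bound for $\|w\|_{E,I_n}$. Taking the maximum over $n$,

$$\|v\|_E+\|\theta\|_{\mathbb S}\le C(\mathcal N+\mathcal R).\tag{16}$$

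Now apply (5) on each interval $(0,t_n)$ and use (16):

$$\mathcal N^2\le|v(0)|_E^2+2\|\theta\|_{\mathbb S}\sum_n\varrho_n+2\|g\|_{\rm src}\|v\|_E\le|v(0)|_E^2+C\mathcal R(\mathcal N+\mathcal R).$$

Thus $\mathcal N\le C(|v(0)|_E+\mathcal R)$. Substituting in (16) proves (3).

The three consequences follow from particular choices in (3).

1. Take $v=U\theta$ and $g=0$. This gives the inf-sup condition, so the square system (2) is invertible.
2. Take $v=Uf_h-G$, $\theta=f_h$ and $g=-\ddot G-D^*DG$. The supremum vanishes by (2). Both $\|g\|_{\rm src}$ and $\|G\|_E$ are at most $C\big(|G(0)|_E+\int_0^T|\dot G|_E\,dt\big)$.
3. Take $v=U(f-f_h)$, $\theta=\psi-f_h$ and $g=f-\psi$. The supremum vanishes by (2), because $X$ annihilates $\mathcal V_0$. ∎

## 7. Proofs of Theorems 2 and 3

### Theorem 2, part 1

Let $\eta$ be of class $W^{1,1}$ on each step, with values in $\mathcal V'$. On $I_n$ put $y=(\tau_n^{-2}+L)^{-1}\eta$, $F=\tau_n^{-2}y$ and $K=Dy$. Then $\eta=F+D^*K$ and $\|y\|_{\tau_n}=\|\eta\|_{*,\tau_n}$. Consequently

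$$\|\eta\|_{\rm src}\le C\sum_n\Big(\sup_{I_n}\|\eta\|_{*,\tau_n}+\int_{I_n}\|\dot\eta\|_{*,\tau_n}\,dt\Big).$$

Let $\Pi$ be the $L^2$ projection in time onto piecewise polynomials of degree $p$. Taylor's formula on each step and the last inequality give

$$\|g-\Pi g\|_{\rm src}\le C\sum_n\tau_n^k\int_{I_n}\|g^{(k+1)}\|_{*,\tau_n}\,dt,\qquad 0\le k\le p.\tag{17}$$

Using $(1+L)^{-1}$ on all of $(0,T)$ instead gives $\|f-Pf\|_{\rm src}\le2e_Y(f)$. Together with (17) for $k=0$, this yields

$$\|\Pi(f-Pf)\|_{\rm src}\le Ce_Y(f).\tag{18}$$

Choose $\psi=\Pi Pf$ in (4). Since $f-\psi=(f-\Pi f)+\Pi(f-Pf)$, the error estimate follows from (17) and (18).

For each $g\in\mathcal V'$, the spectral theorem shows that $\|g\|_{*,\tau}$ decreases to zero as $\tau\downarrow0$. By dominated convergence, the sum is $o(\tau^p)$.

In case (a), the multiplicative trace inequality gives

$$\|v\|_{L^2(\Gamma)}^2\le C\|v\|\,\|v\|_{H^1}\le C\tau\|v\|_\tau^2 .$$

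By duality, $\|\phi\delta_\Gamma\|_{*,\tau}\le C\tau^{1/2}\|\phi\|_{L^2(\Gamma)}$.

In case (b), extend $\varphi\in H^{1/2}(\Gamma)$ boundedly to $u\in H^1(\Omega)$, and set $u_\tau=(1-\operatorname{dist}(\cdot,\Gamma)/\tau)_+\,u$. The boundary-strip inequality $\|u\|_{L^2(\Omega\cap\Gamma_\tau)}\le C\tau^{1/2}\|u\|_{H^1(\Omega)}$ gives

$$\langle v\cdot\nu,\varphi\rangle_\Gamma=\int_\Omega(u_\tau\operatorname{div}v+v\cdot\nabla u_\tau)\le C\tau^{1/2}\|\varphi\|_{H^{1/2}(\Gamma)}\|v\|_\tau .$$

So $\|g\|_{*,\tau}\le C\tau^{1/2}\|g\|_*$ for all $g\in X$. This proves both $O(\tau^{p+1/2})$ statements. ∎

### Theorem 2, part 2

We subtract an outgoing geometrical-optics wave which carries the temporal projection error and is invisible to the test functions.

Put $\eta=\phi-\Pi\phi$ and $e(t)=\int_0^t\eta$, both extended by zero to $t<0$. Since $e(t_n)=0$ for all $n$,

$$\|e\|_{L^2(0,T;H^1(\Gamma))}\le\mathcal B:=\|\eta\|_{L^2(0,T;H^1(\Gamma))}\le C\tau^{p+1}\|\phi^{(p+1)}\|_{L^2(0,T;H^1(\Gamma))}.$$

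Use normal coordinates $x=y+s\nu(y)$ in a tubular neighbourhood of $\Gamma$. Let $\zeta(s)$ be a smooth cutoff supported there and equal to $1$ near $s=0$. By (W),

$$B(y):=A(\nu(y))^TA(\nu(y))=\sum_jc_j^2Q_j(y).$$

The spectral projections $Q_j$ are smooth, because the eigenvalues lie in a fixed finite set. The range condition gives $\sum_jQ_j\eta=\eta$. Define

$$w_0(t,y,s)=\sum_j\frac1{2c_j}Q_j(y)\,e(t-|s|/c_j,y),\qquad w=\zeta w_0 .$$

The one-dimensional fundamental solution gives $(\partial_t^2-B\partial_s^2)w_0=\eta\delta_\Gamma$.

Write $D=A(\nu)\partial_s+D_1$ and $D^*=-A(\nu)^T\partial_s+D_2$, where $D_1$ and $D_2$ have smooth coefficients and differentiate only in $y$. Then

$$\ddot w+Lw=\eta\delta_\Gamma+F+D^*K,$$

where

$$K=D_1w,\qquad F=D_2\big(A(\nu)\partial_sw\big)-B\big(\zeta''w_0+2\zeta'\partial_sw_0\big).$$

Each of $w,\dot w,\nabla w,F,\dot K$ is a finite sum of terms $z(t-|s|/c_j,y)$ with bounded time-independent coefficients. Here $z$ is $e$, $\eta$, or a first tangential derivative of one of them. Changing variables from $s$ to $t-|s|/c_j$ shows that each term has $L^2(\mathbb R^d)$ norm at most $C\mathcal B$ at every time. Each term is also continuous in time with values in $L^2$, by continuity of translations. Hence $w\in\mathcal E\cap C([0,T];H^1)$, its initial data vanish, and

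$$\|w\|_E+\|F+D^*K\|_{\rm src}\le C(1+T)\mathcal B.\tag{19}$$

Let $q$ be a polynomial of degree at most $p$. The $H^1$ function

$$q(t_n)w(t_n)-q(t_{n-1})w(t_{n-1})-\int_{I_n}\dot q\,w\,dt$$

has trace $\sum_j(2c_j)^{-1}Q_j\int_{I_n}q\eta\,dt=0$ on $\Gamma$. It therefore belongs to $\mathcal V_0$. It follows that $b(w,\psi)=0$ for every $\psi\in\mathbb S$.

Now apply (3) with

$$v=U(f-f_h)-w,\qquad \theta=\Pi Pf-f_h,\qquad g=\Pi(f-Pf)-F-D^*K .$$

The initial term and the supremum vanish. The result follows from (18) and (19). ∎

### Theorem 3

Test (2) with $\psi=\mathbf 1_{(0,t_n)}f_h$. Then (5) gives $|v_h(t_n)|_E=|v(0)|_E$. Applying (3) to $v_h$, with $\theta=f_h$ and $g=0$, gives the bound at all times.

The exact evolution also conserves energy. So the linear maps from the initial data to $v-v_h$, measured in $\|\cdot\|_E$, are uniformly bounded. It suffices to prove convergence for a dense set of data.

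Take data in the range of $\mathbf 1_{[0,k]}(L_0)$ for some $k$. Such data are dense in $\mathcal V_0\times H$. For them, $v\in C^\infty([0,T];\mathcal V_0)$ and $f:=\ddot v+Lv\in C^\infty([0,T];X)$. By uniqueness $v=v^{\rm free}+Uf$, so $f$ is an exact density and $v-v_h=U(f-f_h)$. Dominated convergence gives $e_Y(f)\to0$. Part 1 of Theorem 2 now gives $\|v-v_h\|_E\to0$, including when $p=0$. ∎

## 8. Scope

The theorems concern exact evaluation of the Galerkin integrals, and discrete spaces that are tensor products on each time slab. The constant comes from a contradiction argument, and its dependence on $p$ is not tracked.

The stability proof uses assumption (G) only through Lemma 7. It therefore extends to any other set for which Corollary 8 holds, but we make no claim for general Lipschitz boundaries. The one-equation FEM–BEM coupling left open in [14] is a separate question and is not settled here.
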